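\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ima}{\mathrm i}
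\newcommand{\UM}{U\mathcal M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ob}{ob}
\newcommand{\tob}{\widetilde{\mathrm{ob}}}

\title[Crossed module actions and lifting obstructions]{Crossed module actions\\ and the realisation of lifting obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine which lifting obstructions occur for kernels of countable groups on UHF algebras and on strongly self-absorbing \(\Cst\)-algebras in the UCT class. This proves Izumi's three realisation conjectures, with no finiteness assumption on the group. We also show that a crossed module whose cokernel is a Lie group acts on a separable, nuclear, stable, \(\cO_\infty\)-stable \(\Cst\)-algebra once it acts up to coherent homotopy. Hence a Lie group action on the spectrum of a continuous trace algebra~\(A\) lifts to \(A\otimes\cO_\infty\otimes\K\) exactly when the Dixmier--Douady class extends to the Borel construction.
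\end{abstract}

\maketitle

\section{Introduction}

In the operator algebraic approach to topological T-duality, a spacetime with \(H\)-flux is a continuous trace \(\Cst\)-algebra~\(A\) whose spectrum carries an action of~\(\T^n\). Its dual is the crossed product for an \(\R^n\)-action on~\(A\) that lifts this action~\cite{MR}. Such a lift may be obstructed by a class in third group cohomology~\cite{CKRW}, and non-associative algebras were proposed in~\cite{BHM} to cover the missing cases. Meyer and Pennig~\cite{MP} found a crossed module with cokernel~\(\R^n\) that always acts. The obstruction reappears as the character through which its kernel acts. Two general questions lie behind this result. When does an action on the spectrum lift to the algebra? And which obstruction classes can a given algebra carry?

The second question is already hard for simple~\(A\). A \emph{\(G\)-kernel} on~\(A\) is a homomorphism \(\kappa\colon G\to\Out(A)\). Lifting it gives automorphisms~\(\alpha_g\), unitaries~\(u(g,h)\) and scalars \(\omega(g,h,k)\in\T\) with
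\begin{equation}
  \label{eq:kernel}
  \begin{aligned}
    \alpha_g\alpha_h &= \Ad u(g,h)\circ\alpha_{gh},\\
    \alpha_g(u(h,k))\,u(g,hk) &= \omega(g,h,k)\,u(g,h)\,u(gh,k).
  \end{aligned}
\end{equation}
The class \(\ob(\kappa)=[\omega]\in H^3(G,\T)\) is the \emph{lifting obstruction}, and we say that it is \emph{realised} on~\(A\). For countable~\(G\), every class is realised on the hyperfinite \(\mathrm{II}_1\) factor~\cite{VJ}. For \(\Cst\)-algebras, Evington and Gir\'on Pacheco~\cite{EGP} and Izumi~\cite{Izu} found restrictions that come from K-theory. Let~\(\fP\) be a set of primes, let \(\Mat_\fP=\bigotimes_{p\in\fP}\Mat_{p^\infty}\), and let \(\mu_\fP\cong\Z[1/\fP]/\Z\) be the discrete group of roots of unity whose orders are products of primes in~\(\fP\). Izumi makes the following conjectures in \cite[Sections 2 and~3.2]{Izu}, the last two under a cohomological finiteness condition on~\(G\):
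\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} every class of finite order~\(r\) is realised on~\(\Mat_{r^\infty}\);
\item\label{I2} every class in \(H^3(G,\mu_\fP)\) is the tracial refinement~\(\ob_\tau\) of the obstruction of a kernel on~\(\Mat_\fP\);
\item\label{I3} every class in \(H^3(G,\R\times\mu_\fP)\) is the K-theoretic refinement~\(\tob\) of the obstruction of a kernel on \(\cO_\infty\otimes\Mat_\fP\).
\end{enumerate}
He proves special cases, among them \ref{I1} for finite Abelian groups and \ref{I2} for~\(\Z^n\). Kitamura~\cite{Kit} treats cyclic groups on Cuntz algebras, and Gir\'on Pacheco and Szab\'o~\cite{GPS} treat Rokhlin kernels of finite groups. All three obstructions are described through crossed modules in~\cite{GIP}, and Pennig and Tridimas~\cite{PT} build infinite loop spaces with the conjectures of~\cite{Izu} in view.

We prove \ref{I1}--\ref{I3} for all countable groups. This completes the following table of the classes in \(H^3(G,\T)\) that are realised. It contains all infinite-dimensional strongly self-absorbing \(\Cst\)-algebras in the UCT class.
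\[
\begin{array}{l|l}
  \text{algebra} & \text{realised classes}\\\hline
  \text{UHF, with \(\fP\) the primes of infinite multiplicity} & \text{image of }H^3(G,\mu_\fP)\\
  \text{Jiang--Su algebra }\mathcal Z & 0\\
  \cO_\infty\otimes\Mat_\fP\text{, including }\cO_\infty & \text{image of }H^3(G,\R)\oplus H^3(G,\mu_\fP)\\
  \cO_2 & \text{all}
\end{array}
\]
The second and fourth rows and the arguments for the upper bounds are from \cite{EGP,Izu}. The existence statements in the first and third rows are new (Theorems \ref{the:UHF} and~\ref{the:pi}). We prove the last two rows for all Lie groups, with measurable cohomology. For compact groups on von Neumann factors, the analogous problem is studied in \cite{Nis,BK}.

The purely infinite cases come from a general principle, which also bears on our first question. Let~\(\cH\) be a crossed module whose cokernel~\(G\) is a Lie group. Let~\(A\) be separable, nuclear, stable and \(\cO_\infty\)-stable, with arbitrary primitive ideal space. Then
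\[
\cH\text{ acts on }A\quad\Longleftrightarrow\quad\cH\ltimes EG\text{ acts on }A,
\]
where on both sides we prescribe the action on \(\Prim A\) and the central character (Corollary~\ref{cor:principle}). The right-hand side is a problem about bundles over~\(BG\). So there is no analytic obstruction to the existence of actions.

For a stable Kirchberg algebra~\(A\) we get more. Every map \(BG\to B{\Aut(A)}\) is homotopic to one that comes from an action, and its homotopy class determines the action after tensoring with a fixed model action (Theorem~\ref{the:Kirchberg}). For torsion-free amenable groups, the corresponding statement is the conjecture of Izumi and Matui~\cite{IM}, proved by Meyer~\cite{Mey} and Gabe and Szab\'o~\cite{GS}. We need neither assumption on the group. For a continuous trace algebra~\(A\) with spectrum~\(X\), an action of~\(G\) on~\(X\) lifts to \(A\otimes\cO_\infty\otimes\K\) if and only if the Dixmier--Douady class lies in the image of
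\[
H^3\bigl((X\times EG)/G,\Z\bigr)\to H^3(X,\Z)
\]
(Theorem~\ref{the:CT}). For compact groups, this criterion holds without~\(\cO_\infty\) by~\cite{AS}. For~\(\R^n\), it says that \(\cO_\infty\) removes the obstruction to T-duality. The \(\cO_2\)-stable case, where every action on the primitive ideal space lifts, is due to Pagliero~\cite{Pag}.

Our proof of the principle replaces~\(EG\) by a \(\Cst\)-algebra that lives over~\(EG\) and is KK-equivalent to~\(\C\). Meyer~\cite{Mey} uses the proper algebra of Higson and Kasparov in this way. That algebra is \emph{equivariantly} KK-equivalent to~\(\C\), which restricts the group. A non-equivariant equivalence is enough for existence questions, and we obtain one for all Lie groups from a variant of the construction in~\cite{HKT}. Unwanted ideals are then removed with a Toeplitz algebra, as in \cite{Kum,Mey}.

This method destroys traces, so UHF algebras need another one. Following \cite{VJ,CJ}, we take a crossed product by the group~\(H^2\) of a crossed module. The difficulty is to control its K-theory. We show that~\(H^2\) may be chosen to be both locally nilpotent and acyclic. Acyclic groups of unitriangular matrices with prescribed centre go back to Berrick~\cite{Ber}. We make such a group carry a given \(3\)-cocycle by imitating the way an anomaly appears at the end of a spin chain~\cite{EN}.

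\section{Crossed modules and their actions}
\label{sec:crossed}

Lie groups are finite-dimensional and second countable, so that countable discrete groups are included. For a Lie group~\(G\), we write \(H^*(G,-)\) for Moore's measurable cohomology~\cite{Moo}, and the maps \(\alpha\) and~\(u\) in~\eqref{eq:kernel} are required to be Borel. We give \(\Aut(A)\) the point-norm topology and the group \(\UM(A)\) of unitary multipliers the strict topology. Unless another base is specified, a \emph{principal \(G\)-bundle} is a left principal bundle over a non-empty, countable, locally finite simplicial complex. We choose \(EG\to BG\) of this form.

\begin{definition}
  A \emph{crossed module over~\(G\)} consists of Polish groups \(H^1\) and~\(H^2\), a continuous homomorphism \(\partial\colon H^2\to H^1\) with closed range and cokernel~\(G\), and a continuous action~\(c\) of~\(H^1\) on~\(H^2\) with \(\partial(c_hk)=h\partial(k)h^{-1}\) and \(c_{\partial k}(k')=kk'k^{-1}\).

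  An \emph{action} of such a crossed module~\(\cH\) on~\(A\) is a pair of continuous homomorphisms \(\alpha\colon H^1\to\Aut(A)\), \(u\colon H^2\to\UM(A)\) with \(\alpha_{\partial k}=\Ad u_k\) and \(\alpha_h(u_k)=u_{c_hk}\). It induces an action of~\(G\) on \(X=\Prim A\), and \(u\) restricts to the \emph{central character} \(\chi\colon\ker\partial\to C(X,\T)\). These two data form the \emph{type} of the action.
\end{definition}

Assume that \(H^1\) fixes \(Z=\ker\partial\). Choose a Borel section \(s\colon G\to H^1\) and a Borel map \(m\colon G\times G\to H^2\) with \(s(g)s(h)=\partial(m(g,h))s(gh)\). The \emph{class} of~\(\cH\) in \(H^3(G,Z)\) is represented by
\[
\zeta(g,h,k)=c_{s(g)}(m(h,k))\,m(g,hk)\,m(gh,k)^{-1}m(g,h)^{-1}.
\]
For an action of~\(\cH\), the maps \(\alpha_{s(g)}\) and \(u_{m(g,h)}\) satisfy~\eqref{eq:kernel} with \(\omega=\chi\circ\zeta\). All our kernels arise in this way. Some authors require kernels to be injective. On the algebras in our table, this is achieved by tensoring with an outer action, namely, a Bernoulli shift on~\(\mathcal Z\) or a faithful quasi-free action on~\(\cO_\infty\). This changes none of the obstructions.

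\begin{definition}
  \label{def:over_E}
  Let~\(E\) be a \(G\)-space. An \emph{action of \(\cH\ltimes E\)} on~\(A\) is a pair of continuous maps \(\alpha\colon H^1\times E\to\Aut(A)\), \(u\colon H^2\times E\to\UM(A)\) such that
  \begin{enumerate}
  \item \(\alpha(hh',e)=\alpha(h,h'e)\alpha(h',e)\) and \(u(kk',e)=u(k,e)u(k',e)\);
  \item \(\alpha(\partial k,e)=\Ad u(k,e)\) and \(\alpha(h,e)(u(k,e))=u(c_hk,he)\);
  \item the homeomorphism of \(\Prim A\) induced by \(\alpha(h,e)\) is independent of~\(e\), and so is \(u(k,e)\) for \(k\in\ker\partial\).
  \end{enumerate}
  The data in~(c) form its \emph{type}.
\end{definition}

If \(H^2\) is trivial, then an action of \(G\ltimes EG\) describes a bundle over~\(BG\) with fibre~\(A\), through a trivialisation of its pull-back to~\(EG\). This is why we regard actions of \(\cH\ltimes EG\) as actions up to coherent homotopy.

We shall use two known results repeatedly. For an open set \(U\subseteq\Prim A\), let \(A(U)\) be the corresponding ideal.

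\begin{theorem}[Kirchberg, see {\cite[Theorem~G]{Gabe}}]
  \label{the:class}
  Two separable, nuclear, stable, \(\cO_\infty\)-stable \(\Cst\)-algebras with primitive ideal space~\(X\) are isomorphic over~\(X\) if they are \(\mathrm{KK}(X)\)-equivalent.
\end{theorem}

\begin{theorem}[Dadarlat--Pennig \cite{DP}]
  \label{the:DP}
  Let \(D\) be \(\cO_\infty\otimes\Mat_\fP\) or~\(\cO_2\). Then \(\Aut(D\otimes\K)\) has the homotopy type of a CW-complex, with \(\pi_0=K_0(D)^\times\) and \(\pi_i=K_i(D)\) for \(i\ge1\). The tensor product of bundles makes \(B{\Aut(D\otimes\K)}\) an infinite loop space.
\end{theorem}

\section{A \texorpdfstring{\(\Cst\)}{C*}-algebraic model for principal bundles}
\label{sec:model}

For a space~\(E\), let \(K_*(E)\) be its \(\Z/2\)-graded K-homology with compact supports.

\begin{proposition}
  \label{pro:model}
  Let \(G\) be a Lie group and \(E\) a principal \(G\)-bundle. There are a non-zero, separable, nuclear \(\Cst\)-algebra~\(P\) in the UCT class with a continuous \(G\)-action~\(\gamma\), a continuous \(G\)-map \(p\colon\Prim P\to E\), and a \(G\)-equivariant isomorphism \(K_*(P)\cong K_*(E)\). The action~\(\gamma\) is an inductive limit of proper actions.
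\end{proposition}

\begin{proof}
  By theorems of Anderson, Henderson and West, the product of a countable, locally finite simplicial complex with~\(\R^\N\) is homeomorphic to an open subset of~\(\R^\N\) (see~\cite{BP}). So we may assume that the base of~\(E\) is an open set \(U\subseteq\R^\N\). Write \(\R^\N=\R^{2n}\times\R^{>2n}\). Let \(U_n\subseteq\R^{2n}\) be the largest open set with \(U_n\times\R^{>2n}\subseteq U\). Then \(U_n\times\R^2\subseteq U_{n+1}\), and the sets \(U_n\times\R^{>2n}\) exhaust~\(U\). Let \(E_n\) be the restriction of~\(E\) to \(U_n\times\{0\}\). It is homotopy equivalent to the restriction to \(U_n\times\R^{>2n}\), so \(K_*(E)=\varinjlim K_*(E_n)\).

  Make each~\(E_n\) a smooth principal bundle. Choose smooth bundle isomorphisms
  \[
  \psi_n\colon E_n\times\R^2\to E_{n+1}|_{U_n\times\R^2}
  \]
  whose restrictions to \(E_n\times\{0\}\) are equivariantly homotopic to the inclusions. We use them to view \(E_n\times\R^{2k}\) as an open subset of~\(E_{n+k}\).

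  Functional calculus gives an injective, non-degenerate \(^*\)-homomorphism
  \[
  C_0(\T\setminus\{1\})\to C_0(\mathrm{SU}(2)\setminus\{1\},\Mat_2),\qquad f\mapsto(z\mapsto f(z)).
  \]
  It is an isomorphism on K-theory. With a suitable orientation, its suspension is a map \(b\colon C_0(\R^2)\to C_0(\R^2)\otimes C_0(\R^2)\otimes\Mat_2\) that represents the exterior product with the Bott class in the first factor. Let \(\fg\) be the Lie algebra of~\(G\) with the adjoint action. Put
  \[
  P_n=C_0(\fg\times E_n)\otimes C_0(\R^2)\otimes\Mat_{2^n}.
  \]
  Map \(P_n\) to~\(P_{n+1}\) by \(\id\otimes b\otimes\id\), followed by extension by zero from \(\fg\times E_n\times\R^2\) to \(\fg\times E_{n+1}\). These maps are equivariant. Let \((P,\gamma)\) be the inductive limit.

  An invariant connection identifies the tangent bundle of \(\fg\times E_n\) equivariantly with the trivial bundle with fibre \(\fg\oplus\fg\oplus\R^{2n}=\fg_\C\oplus\C^n\). This gives \(G\)-invariant almost complex structures, and \(\psi_n\) preserves them up to homotopy. Poincar\'e duality gives equivariant isomorphisms \(K_*(P_n)\cong K_*(\fg\times E_n)=K_*(E_n)\). It turns the Bott map into the map induced by the zero section, and extension by zero into the map induced by the open inclusion. Thus \(K_*(P)\cong K_*(E)\).

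  Fix~\(n\). The ideals in~\(P_{n+k}\) that belong to the open sets \(E_n\times\R^{2k}\) form an inductive system with non-degenerate connecting maps. Its limit is an ideal~\(I_n\) in~\(P\), and these ideals increase to~\(P\). From stage~\(k\) on, the connecting maps are linear over \(C_0(E_n\times\R^{2k})\). So we get compatible continuous maps \(\Prim I_n\to E_n\times\R^{2k}\) for all~\(k\), that is, a continuous map \(\Prim I_n\to E_n\times\R^{>2n}\). These combine to a \(G\)-map from \(\Prim P\) to the increasing open union~\(E'\) of the spaces \(E_n\times\R^{>2n}\). A partition of unity on \(U=E'/G\) gives a \(G\)-map from~\(E'\) to the mapping telescope of these spaces. The telescope maps equivariantly to~\(E\) because the projections \(E_n\times\R^{>2n}\to E_n\subseteq E\) are compatible up to equivariant homotopy. Let~\(p\) be the composite.
\end{proof}

The map~\(p\) lets us substitute the variable \(e\in E\) into~\(P\).

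\begin{lemma}
  \label{lem:twist}
  Let \(\varphi\colon E\to\Aut(A)\) and \(w\colon E\to\UM(A)\) be continuous. There are unique \(\varphi_P\in\Aut(A\otimes P)\) and \(w_P\in\UM(A\otimes P)\) with
  \[
  (\id\otimes\rho)\circ\varphi_P=\varphi(e)\otimes\rho,\qquad(\id\otimes\rho)(w_P)=w(e)\otimes1
  \]
  for all irreducible representations~\(\rho\) of~\(P\), where \(e=p(\ker\rho)\). Both constructions are multiplicative and continuous for uniform convergence on compact sets, and
  \[
  \varphi_P\circ(\id\otimes\gamma_g)=(\id\otimes\gamma_g)\circ(\varphi\circ g)_P,\qquad
  (\id\otimes\gamma_g)\bigl((w\circ g)_P\bigr)=w_P.
  \]
  If \(\varphi(e)(I)=J\) for two ideals \(I,J\) and all~\(e\), then \(\varphi_P(I\otimes P)=J\otimes P\).
\end{lemma}

\begin{proof}
  The norm of \(x\in A\otimes P\) is \(\sup_\rho\lVert(\id\otimes\rho)(x)\rVert\). Let \(a\colon E\to A\) be bounded and continuous, \(y\in P\) and \(\varepsilon>0\). The set of primitive ideals where~\(y\) has norm at least~\(\varepsilon\) is quasi-compact. On this set, \(a\circ p\) is \(\varepsilon\)-close to a finite sum \(\sum f_ia_i\), where the~\(a_i\) are values of~\(a\) and \(f_i\in C_b(\Prim P)\) satisfy \(f_i\ge0\), \(\sum f_i\le1\). As \(\varepsilon\to0\), the elements \(\sum a_i\otimes f_iy\) converge to an element \(a\cdot y\) with \((\id\otimes\rho)(a\cdot y)=a(e)\otimes\rho(y)\). It depends continuously on~\(a\) for bounded convergence that is uniform on compact sets. For \(a_0\in A\), apply this to the functions \(\varphi(\cdot)(a_0)\), \(w(\cdot)a_0\) and \(a_0w(\cdot)\). This defines \(\varphi_P\) and~\(w_P\) on elementary tensors, and shows the statement about ideals. The norm formula extends them to \(A\otimes P\), and the algebraic identities may be checked after applying \(\id\otimes\rho\).
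\end{proof}

\section{Lifting actions to \texorpdfstring{\(\cO_\infty\)}{O-infinity}-stable algebras}
\label{sec:lifting}

Let \((\alpha,u)\) be an action of \(\cH\ltimes E\) on~\(A\), and let \(X=\Prim A\). Put \(B=A\otimes P\) and \(B(U)=A(U)\otimes P\). By Lemma~\ref{lem:twist} and Definition~\ref{def:over_E},
\begin{equation}
  \label{eq:beta}
  \beta_h=(\id\otimes\gamma_h)\circ\alpha(h,\cdot)_P,\qquad v_k=u(k,\cdot)_P
\end{equation}
is an action of~\(\cH\) on~\(B\). It satisfies
\begin{equation}
  \label{eq:over_X}
  \beta_h(B(U))=B(hU),\qquad v_k=\chi(k)\in C(X,\T)\quad\text{for }k\in\ker\partial.
\end{equation}
The algebra~\(B\) has too many ideals. We now remove those that are not of the form~\(B(U)\).

\begin{lemma}
  \label{lem:Toeplitz}
  Let \(A\) and \(P\neq0\) be separable and nuclear, and let \((\beta,v)\) be an action of~\(\cH\) on \(B=A\otimes P\) with~\eqref{eq:over_X}. Then \(B\) embeds equivariantly and non-degenerately into a separable, nuclear \(\Cst\)-algebra~\(\cT\) with an \(\cH\)-action such that
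  \begin{enumerate}
  \item the ideals \(\cT(U)\) generated by~\(B(U)\) identify \(\Prim\cT\) with~\(X\);
  \item the embedding is a \(\mathrm{KK}(X)\)-equivalence, and also a \(\mathrm{KK}^G\)-equivalence if \(H^2\) is trivial.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Represent~\(P\) faithfully and non-degenerately on a separable Hilbert space~\(L\). Let \(F_0\) be the Hilbert \(B\)-module \(L\otimes B\) with the left action \((a\otimes y)(\ell\otimes b)=y\ell\otimes(a\otimes1)b\). The left and right actions of \(C_b(X)\) on~\(F_0\) agree. For \(b\in B\), let \(A(U_b)\) be the ideal generated by the slices of~\(b\) with respect to vector functionals on~\(L\). Since \(P\) is exact, \(U_b\) is the smallest open set with \(b\in B(U_b)\). Hence \(U_{\beta_h(b)}=hU_b\). The closed span of \(\langle F_0,bF_0\rangle\) is~\(B(U_b)\).

  We induce~\(F_0\) to an equivariant correspondence. Consider the bounded Borel functions \(\xi\colon H^1\to F_0\) that vanish outside the preimage of a compact subset of~\(G\) and satisfy \(\xi(\partial(k)h)=v_k\xi(h)v_k^*\). This condition is vacuous for \(k\in\ker\partial\) by~\eqref{eq:over_X}. So the values of~\(\xi\) on a Borel section \(s\colon G\to H^1\) may be prescribed freely. Using a right Haar measure, define
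  \begin{gather*}
    (a\xi b)(h)=\beta_h(a)\,\xi(h)\,\beta_h(b),\qquad(V_{h'}\xi)(h)=\xi(hh'),\\
    \langle\xi,\eta\rangle=\int_G\beta_h^{-1}\langle\xi(h),\eta(h)\rangle\,\mathrm dh;
  \end{gather*}
  the integrand depends only on the image of~\(h\) in~\(G\). The Hausdorff completion~\(F_1\) is a non-degenerate correspondence over~\(B\). The map that sends~\(\xi\) to the function \(g\mapsto(1\otimes\beta_{s(g)}^{-1})\xi(s(g))\) identifies it with \(L^2(G)\otimes L\otimes B\) as a right module. So \(F_1\) is separable. The maps~\(V_h\) form an action of~\(H^1\) with
  \[
  V_h(a\xi b)=\beta_h(a)V_h(\xi)\beta_h(b),\qquad
  \langle V_h\xi,V_h\eta\rangle=\beta_h\langle\xi,\eta\rangle,\qquad
  V_{\partial k}\xi=v_k\xi v_k^*;
  \]
  the last equation uses \(h\partial(k)=\partial(c_hk)h\) and \(v_{c_hk}=\beta_h(v_k)\).

  We claim that
  \begin{equation}
    \label{eq:full}
    \overline{\operatorname{span}}\,\langle F_1,bF_1\rangle=B(U_b)\qquad\text{for all }b\in B.
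  \end{equation}
  The left-hand side is an ideal~\(J\). It is contained in~\(B(U_b)\) because all the integrands are. Let \(\xi_0,\eta_0\in F_0\). Take \(\xi\circ s\) and \(\eta\circ s\) equal to \(\xi_0\) and~\(\eta_0\) on a relatively compact Borel set, and zero elsewhere. Letting this set vary shows that \(\beta_{s(g)}^{-1}\langle\xi_0,\beta_{s(g)}(b)\eta_0\rangle\in J\) for almost all~\(g\). Since \(F_0\) is separable, one~\(g\) works for all \(\xi_0,\eta_0\). Then \(J\supseteq\beta_{s(g)}^{-1}(B(gU_b))=B(U_b)\).

  Let \(F\) be the direct sum of countably many copies of~\(F_1\), and let~\(\cT\) be its Toeplitz algebra~\cite{Pim}. It is separable and nuclear, and it contains~\(B\) non-degenerately. The pairs \((\beta_h,V_h)\) induce a homomorphism \(H^1\to\Aut(\cT)\). This is Borel by Fubini's theorem, and so continuous because both groups are Polish. Together with~\(v\) it is an action of~\(\cH\).

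  Let \(J\) be an ideal in~\(\cT\). If \(b\in J\cap B\), then \(\langle F,bF\rangle\subseteq J\cap B\). So \(J\cap B=B(U)\) for some~\(U\) by~\eqref{eq:full}. For any~\(U\), the same equation shows that \(F/FB(U)\) is a correspondence over \(B/B(U)\) and that it is an infinite direct sum of correspondences with faithful left action. By \cite[Theorem~3.1]{FR}, a Toeplitz representation of a direct sum is faithful on the Toeplitz algebra if the coefficient algebra acts faithfully on the orthogonal complement of the ranges of any finite number of summands. In our case, this holds as soon as the representation is injective on \(B/B(U)\), because the complement contains the range of another summand. Thus \(J\) is the kernel of the canonical map from~\(\cT\) to the Toeplitz algebra of \(F/FB(U)\). For every~\(U\), this kernel meets~\(B\) in~\(B(U)\), and hence so does~\(\cT(U)\). This proves~(a).

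  The inclusion \(B\to\cT\) is a KK-equivalence by \cite[Theorem~4.4]{Pim}. In Pimsner's inverse cycle and in his homotopy, \(B\) acts by its natural left action, or by zero, on the modules \(F^{\otimes n}\) and \(F^{\otimes n}\otimes_B\cT\). Since \(B(U)F\subseteq FB(U)\) and \(B(U)\) generates~\(\cT(U)\), all these cycles are cycles over~\(X\). For group actions they are also equivariant, see \cite[Remark~4.10]{Pim}. This proves~(b).
\end{proof}

\begin{theorem}
  \label{the:main}
  Let \(\cH\) be a crossed module over a Lie group~\(G\) and let \(A\) be separable and nuclear. Let \(D\) be \(\cO_\infty\otimes\Mat_\fP\) or~\(\cO_2\), and let \(E\) be a principal \(G\)-bundle with \(\tilde H_*(E,K_0(D))=0\). If \((\alpha,u)\) is an action of \(\cH\ltimes E\) on~\(A\), then there is an action of~\(\cH\) on \(A\otimes D\otimes\K\) of the same type.

  If all the maps \(\alpha(h,\cdot)\colon E\to\Aut(A)\) are homotopic to the constant map~\(\id_A\), then this action may be chosen to be trivial on K-theory.
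\end{theorem}

\begin{proof}
  Take \(P\) from Proposition~\ref{pro:model} and apply Lemma~\ref{lem:Toeplitz} to the action~\eqref{eq:beta}. We get an action of the required type on \(\cT\otimes D\otimes\K\). The map from~\(E\) to a point gives
  \[
  K_*(P\otimes D)\cong K_*(E)\otimes K_0(D)\cong K_*(D)
  \]
  by the K\"unneth formula and the Atiyah--Hirzebruch spectral sequence. So \(P\otimes D\) is KK-equivalent to~\(D\), and \(\cT\otimes D\otimes\K\) is \(\mathrm{KK}(X)\)-equivalent to \(A\otimes D\otimes\K\). Theorem~\ref{the:class} gives an isomorphism over~\(X\), along which we transport the action.

  The displayed isomorphism is equivariant. Hence \(\gamma_g\otimes\id_D\) is the identity on K-theory and, by the UCT, in KK-theory. Under the additional assumption, \(\alpha(h,\cdot)_P\) is homotopic to the identity. So \(\beta_h\otimes\id_D\) acts trivially on \(K_*(B\otimes D)\cong K_*(\cT\otimes D)\).
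\end{proof}

\begin{corollary}
  \label{cor:principle}
  Let \(A\) be separable, nuclear, stable and \(\cO_\infty\)-stable. There is an action of~\(\cH\) on~\(A\) of a given type if and only if there is an action of \(\cH\ltimes EG\) on~\(A\) of that type.
\end{corollary}

\begin{proof}
  An action of~\(\cH\) is an action of \(\cH\ltimes EG\) that does not depend on~\(e\). The converse is Theorem~\ref{the:main} for \(D=\cO_\infty\), since \(A\otimes\cO_\infty\otimes\K\cong A\) over~\(X\).
\end{proof}

\subsection{Group actions on Kirchberg algebras}

An action~\(\alpha\) of~\(G\) on~\(A\) gives the bundle \((EG\times A)/G\) over~\(BG\). We now show that our construction reaches all bundles.

\begin{theorem}
  \label{the:Kirchberg}
  For each Lie group~\(G\) there is a continuous action~\(\nu\) on \(\cO_\infty\otimes\K\) with the following properties. Let \(A\) be a stable Kirchberg algebra.
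  \begin{enumerate}
  \item Every locally trivial bundle over~\(BG\) with fibre~\(A\) is isomorphic to the bundle of a continuous action of~\(G\) on~\(A\).
  \item Two actions \(\alpha,\alpha'\) on~\(A\) have isomorphic bundles if and only if \(\alpha\otimes\nu\) and \(\alpha'\otimes\nu\) are cocycle conjugate.
  \end{enumerate}
  So the cocycle conjugacy classes of actions of the form \(\alpha\otimes\nu\) are in bijection with \([BG,B{\Aut(A)}]\).
\end{theorem}

\begin{proof}
  Take \((P,\gamma)\) for \(E=EG\). As an inductive limit of proper actions, \(\gamma\) is amenable~\cite{OS}. So it is \(\mathrm{KK}^G\)-equivalent to an amenable, isometrically shift-absorbing action~\(\nu\) on a stable Kirchberg algebra, see \cite{OS} and \cite[Section~3]{GS}. This algebra is KK-equivalent to~\(\C\), so it is \(\cO_\infty\otimes\K\). Let \(\mathcal P\) and~\(\mathcal N\) be the bundles of \(\gamma\) and~\(\nu\).

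  We identify bundles with their section algebras. A \(\mathrm{KK}^G\)-equivalence induces a \(\mathrm{KK}(BG)\)-equivalence of bundles (see \cite[Section~3]{Mey}). For bundles of stable Kirchberg algebras, this gives an isomorphism by Theorem~\ref{the:class}. Here the section algebras are stable and \(\cO_\infty\)-stable because they are inductive limits of their ideals over finite-dimensional open sets, which have these properties by~\cite{HRW}. In particular, such bundles absorb the trivial bundle with fibre \(\cO_\infty\otimes\K\). By Theorem~\ref{the:DP}, tensoring with~\(\mathcal N\) permutes their isomorphism classes.

  For~(a), we may therefore write the given bundle as \(\mathcal A\otimes\mathcal N\). Trivialising the pull-back of~\(\mathcal A\) to~\(EG\) gives an action~\(\alpha\) of \(G\ltimes EG\) on~\(A\). The two projections \((EG\times EG)/G\to BG\) are homotopic, so the two pull-backs of~\(\mathcal A\) are isomorphic. An isomorphism is a continuous map \(\varphi\colon EG\times EG\to\Aut(A)\) with \(\varphi(ge,ge')\alpha(g,e')=\alpha(g,e)\varphi(e,e')\). The action~\(\beta\) in~\eqref{eq:beta} then satisfies
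  \[
  \varphi(ge,\cdot)_P\circ\beta_g=(\alpha(g,e)\otimes\gamma_g)\circ\varphi(e,\cdot)_P.
  \]
  Thus the bundle of~\(\beta\) is \(\mathcal A\otimes\mathcal P\), which is \(\mathrm{KK}(BG)\)-equivalent to \(\mathcal A\otimes\mathcal N\). By Lemma~\ref{lem:Toeplitz}, \(\beta\) is \(\mathrm{KK}^G\)-equivalent to an action on \(\cT\otimes\cO_\infty\otimes\K\cong A\). Its bundle is isomorphic to \(\mathcal A\otimes\mathcal N\).

  An isomorphism between the bundles of \(\alpha\) and~\(\alpha'\) is a continuous map \(\varphi\colon EG\to\Aut(A)\) with \(\varphi(ge)\alpha_g=\alpha'_g\varphi(e)\). Then \(\varphi_P\) conjugates \(\alpha\otimes\gamma\) to \(\alpha'\otimes\gamma\). So \(\alpha\otimes\nu\) and \(\alpha'\otimes\nu\) are \(\mathrm{KK}^G\)-equivalent, amenable, isometrically shift-absorbing actions on stable Kirchberg algebras. Such actions are cocycle conjugate by \cite[Theorem~6.2]{GS}. Conversely, cocycle conjugate actions are \(\mathrm{KK}^G\)-equivalent. So their bundles are isomorphic, and we may cancel~\(\mathcal N\).
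\end{proof}

\section{Lifting obstructions on purely infinite algebras}
\label{sec:pi}

Let \(D=\cO_\infty\otimes\Mat_\fP\). We recall Izumi's invariant \cite[Section~3.2]{Izu}. The group~\(U(D)\) is connected with fundamental group \(K_0(D)=\Z[1/\fP]\). The preimage of~\(\T\) in the universal cover~\(\tilde U(D)\) is
\[
K_0^\#(D)=(\R\oplus K_0(D))/\Z(1,-1)\cong\R\times\mu_\fP,\qquad(r,x)\mapsto(r+x,\mathrm e^{-2\pi\ima x}).
\]
It maps to~\(\T\) by \((r,z)\mapsto\mathrm e^{2\pi\ima r}z\). Automorphisms of~\(D\) lift to~\(\tilde U(D)\) and fix~\(K_0^\#(D)\). Lifting \(u(g,h)\) to~\(\tilde U(D)\) in~\eqref{eq:kernel} thus gives a class \(\tob(\kappa)\in H^3(G,\R\times\mu_\fP)\) that maps to~\(\ob(\kappa)\). The covering map has a Borel section, so this works for Lie groups as well.

\begin{theorem}
  \label{the:pi}
  Let \(G\) be a Lie group.
  \begin{enumerate}
  \item Every class in \(H^3(G,\R)\) is \(\tob(\kappa)\) for a \(G\)-kernel~\(\kappa\) on~\(\cO_\infty\).
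  \item A class in \(H^3(G,\T)\) is realised on \(\cO_\infty\otimes\Mat_\fP\) if and only if it lies in the image of \(H^3(G,\R)\oplus H^3(G,\mu_\fP)\).
  \item Every class in \(H^3(G,\T)\) is realised on~\(\cO_2\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  We first explain how to remove the stabilisation. Let \(A_0\) be \(D\) or \(C([0,1],D)\) for a unital Kirchberg algebra~\(D\). Let \((\alpha,u)\) satisfy~\eqref{eq:kernel} on \(A_0\otimes\K\) with central~\(\omega\), and assume that each~\(\alpha_g\) is trivial on~\(K_0\). Put \(q=1\otimes e_{11}\). There are unitary multipliers~\(w_g\) with \(w_g\alpha_g(q)w_g^*=q\). They may be chosen in a Borel way because \(A_0\) is separable and nearby projections are conjugate by unitaries that depend continuously on them. The pair \(\Ad w_g\circ\alpha_g\), \(w_g\alpha_g(w_h)u(g,h)w_{gh}^*\) restricts to the corner \(q(A_0\otimes\K)q=A_0\), with the same~\(\omega\).

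  \emph{Real classes.} A class in \(H^3(G,\R)\) contains a continuous cocycle~\(\zeta\) by \cite[Theorem~3]{Wig}. Let \(M=C(G,\R)\) with the left translation action. Its continuous cohomology vanishes in positive degrees, so \(\zeta\) is the coboundary of a continuous map \(G\times G\to M\). Modulo constants, this map is a cocycle and defines an extension~\(H^1\) of~\(G\) by~\(M/\R\). Then \(M\to H^1\) is a crossed module~\(\cH\) over~\(G\) with kernel~\(\R\) and class~\([\zeta]\).

  Let \(f\) be a cut-off function for the proper action on~\(EG\), so that \(\int_Gf(x^{-1}e)\,\mathrm dx=1\) for a left Haar measure. Put
  \[
  \alpha(h,e)=\id,\qquad u(m,e)(t)=\exp\Bigl(2\pi\ima t\int_Gm(x)f(x^{-1}e)\,\mathrm dx\Bigr).
  \]
  Since \(u(gm,ge)=u(m,e)\), this is an action of \(\cH\ltimes EG\) on \(C([0,1])\). Its central character is \(\chi(r)(t)=\mathrm e^{2\pi\ima tr}\). Apply Theorem~\ref{the:main} and pass to the corner. We get a \(C([0,1])\)-linear solution of~\eqref{eq:kernel} on \(C([0,1],\cO_\infty)\). Its fibres are kernels~\(\kappa_t\) on~\(\cO_\infty\) with \(\omega_t=\mathrm e^{2\pi\ima t\zeta}\). Lift the unitaries in a Borel way to \(C([0,1],\tilde U(\cO_\infty))\). The resulting real cocycles~\(\tilde\omega_t\) depend continuously on~\(t\) and exponentiate to~\(\omega_t\). Hence \(\tilde\omega_1=\tilde\omega_0+\zeta\). The invariant~\(\tob\) is additive for tensor products, and it changes sign when we pass to the complex conjugate algebra \(\overline{\cO_\infty}\cong\cO_\infty\). So \(\tob(\kappa_1\otimes\overline{\kappa_0})=[\zeta]\). This proves~(a).

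  \emph{The remaining classes.} Let \((Z,D)\) be \((\mu_\fP,\cO_\infty\otimes\Mat_\fP)\) or \((\T,\cO_2)\), and let \([\zeta]\in H^3(G,Z)\). Now let \(M\) be the Polish \(G\)-module of measurable maps \(G\times[0,1]\to Z\) modulo null sets, and put \(N=M/Z\). The cohomology of~\(M\) vanishes in positive degrees, and \(H^2(G,N)\) classifies extensions of Polish groups~\cite{Moo}. So there is an extension~\(H^1\) of~\(G\) by~\(N\) such that the crossed module \(\cH=(M\to H^1)\) has class~\([\zeta]\).

  Shrinking supports in~\([0,1]\) shows that \(M\) is contractible and locally contractible. The map \(M\to N\) is locally trivial because \(Z\) is discrete or a compact Lie group. So \(N\) is locally contractible and \(\pi_i(N)=\pi_{i-1}(Z)\). Since \(G\) is finite-dimensional, Michael's selection theorem \cite[Theorem~1.2]{Mic}, applied to the cosets of~\(N\), gives local sections for \(H^1\to G\). In particular, \(H^1\) has countable homotopy groups. So there is a principal \(H^1\)-bundle~\(\hat E\) over a countable, locally finite complex with weakly contractible total space. Then \(E=N\backslash\hat E\) is a principal \(G\)-bundle and \(\hat E\to E\) is a locally trivial \(N\)-bundle. For \(Z=\mu_\fP\), the space~\(E\) is a \(K(\mu_\fP,2)\), which is acyclic with coefficients in~\(\Z[1/\fP]\). Thus \(\tilde H_*(E,K_0(D))=0\) in both cases.

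  On \(L^2(G\times[0,1])\), represent \(M\) by multiplication operators~\(\pi(m)\) and \(G\) by translations~\(\lambda_g\). Then \(\lambda_g\pi(m)\lambda_g^*=\pi(gm)\), and \(\Ad\pi\) descends to~\(N\). Form the bundle \(\mathcal K=(\hat E\times\K)/N\) over~\(E\), where \([n\hat e,a]=[\hat e,\Ad\pi(n)(a)]\). Since \(M\) is Abelian, the formulas
  \[
  h\cdot[\hat e,a]=[h\hat e,\Ad\lambda_h(a)],\qquad u(m,e)=[\hat e,\pi(m)]
  \]
  are well-defined. They satisfy the identities in Definition~\ref{def:over_E}, and \(u(z,e)=z\) for \(z\in Z\).

  Let \(\Aut_0\) be the identity component of \(\Aut(D\otimes\K)\). Its homotopy groups are \(K_0(D)\)-modules by Theorem~\ref{the:DP}. By obstruction theory, all maps from~\(E\) to \(B{\Aut_0}\) or~\(\Aut_0\) are null-homotopic. So \(\mathcal K\otimes D\) is trivial as an \(\Aut_0\)-bundle. A trivialisation turns the formulas above into an action of \(\cH\ltimes E\) on \(D\otimes\K\) for which all the maps \(\alpha(h,\cdot)\) are homotopic to the identity. Theorem~\ref{the:main} and the passage to a corner realise the image of~\([\zeta]\) on~\(D\).

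  This proves~(c). Tensoring with the kernels from~(a) gives the existence in~(b). The condition in~(b) is necessary because \(\tob(\kappa)\) maps to~\(\ob(\kappa)\).
\end{proof}

\section{An acyclic crossed module extension}
\label{sec:acyclic}

From now until the end of Section~\ref{sec:UHF}, \(G\) is a countable discrete group and \(\mu=\mu_\fP\). We call a torsion group a \emph{\(\fP\)-group} if the orders of its elements are products of primes in~\(\fP\).

\begin{proposition}
  \label{pro:acyclic}
  Every class in \(H^3(G,\mu)\) is the class of a crossed module of countable groups with kernel~\(\mu\) in which \(H^2\) is locally nilpotent and acyclic, and the torsion elements of~\(H^2\) form an Abelian \(\fP\)-group.
\end{proposition}

The proof takes up this section. We write~\(\mu\) additively.

\subsection{Moving the cocycle to infinity}

Let \((C_*,d)\) be the normalised bar resolution of~\(G\), and represent the class by an invariant homomorphism \(\zeta\colon C_3\to\mu\) with \(\zeta d=0\). Put \(\Omega=dC_2\subseteq C_1\) and
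\[
\tilde\Omega=(\mu\oplus C_2)\big/\{(-\zeta(x),dx)\mid x\in C_3\}.
\]
This is an extension of \(G\)-modules \(\mu\rightarrowtail\tilde\Omega\twoheadrightarrow\Omega\), and the canonical map \(u\colon C_2\to\tilde\Omega\) satisfies \(ud=\zeta\). Let
\[
\tilde W=\tilde\Omega\oplus\bigoplus_{n\ge0}C_1,\qquad W=\tilde W/\mu=\Omega\oplus\bigoplus_{n\ge0}C_1,
\]
and let \(w_n\colon C_1\to\tilde W\) be the inclusion of the \(n\)th summand. Put
\[
b_n=w_0+\dots+w_{n-1},\qquad u_n=u-b_nd.
\]
The free Abelian group~\(W\) has the \(G\)-submodules
\begin{align*}
  W_{<m}&=\{(z,f_0,\dots,f_{m-1},0,0,\dots)\},\\
  W_{\ge m}&=\{(z,-z,\dots,-z,f_m,f_{m+1},\dots)\}.
\end{align*}
The first family increases to~\(W\). The second decreases, and \(W_{\ge m}\) contains the images in~\(W\) of \(u_n\) and~\(w_n\) for \(n\ge m\). Since \(C_1/\Omega\subseteq C_0\) is free Abelian, there is an additive retraction \(r\colon C_1\to\Omega\). Define
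\[
p_m(z,f_0,f_1,\dots)=(y,f_0+z-y,\dots,f_{m-1}+z-y,0,\dots),\qquad y=r(z+f_m).
\]
Then
\begin{equation}
  \label{eq:pm}
  p_m\text{ projects onto }W_{<m},\qquad p_m(W_{\ge m+1})=0,\qquad(1-p_m)(W)\subseteq W_{\ge m}.
\end{equation}

\subsection{A group of unitriangular matrices}

For \(t\in\Q\cap[0,1]\), let
\[
L_0=\mu,\qquad L_t=\Z\ \text{ for dyadic }t>0,\qquad L_t=W\ \text{ otherwise}.
\]
A homomorphism \(L_t\to L_s\) has \emph{level~\(m\)} if it vanishes on~\(W_{\ge m}\) in case \(L_t=W\) and has range in~\(W_{<m}\) in case \(L_s=W\). These maps are closed under sums and composition, and level~\(m\) implies level \(m+1\). Let~\(\Gamma\) be the group of automorphisms \(1+x\) of \(\bigoplus_tL_t\), where the matrix \(x=(x_{st})_{s<t}\) has finitely many non-zero entries \(x_{st}\colon L_t\to L_s\), each of some level.

This group is locally nilpotent. The entries \(x_{01}\in\Hom(\Z,\mu)\) give a central subgroup~\(\mu\). Deleting the row~\(0\) maps~\(\Gamma\) to a torsion-free group, with kernel \(\bigoplus_{t>0}\Hom(L_t,\mu)\). So the torsion elements of~\(\Gamma\) form an Abelian \(\fP\)-group.

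\begin{lemma}
  The group~\(\Gamma\) is acyclic.
\end{lemma}

\begin{proof}
  It suffices to use coefficients in a field. Let \(n\ge1\), assume that \(H_i(\Gamma)=0\) for \(0<i<n\), and let \(z\in H_n(\Gamma)\). Then \(z\) is primitive, that is, the diagonal maps it to \(z\otimes1+1\otimes z\). The group~\(\Gamma\) is the directed union of subgroups~\(\Gamma'\) consisting of all matrices of a fixed level~\(m\) with entries indexed by a fixed set \(0=t_0<\dots<t_l\). So \(z\) is the image of a primitive class \(z'\in H_n(\Gamma')\) for one such subgroup. Primitivity gives \((qq')_*z'=q_*z'+q'_*z'\) for any two homomorphisms \(q,q'\colon\Gamma'\to\Gamma\) with commuting ranges.

  Let \(q_j\colon\Gamma'\to\Gamma\) be the homomorphism that replaces the rows \(t_0,\dots,t_{j-1}\) of~\(x\) by zero. Then \(q_0\) is the inclusion and \(q_l\) is trivial. So it suffices to prove \((q_j)_*z'=(q_{j+1})_*z'\) for \(j<l\). Put \(L'=\bigoplus_{i>j}L_{t_i}\). Choose \(t_j<t'_{j+1}<\dots<t'_l<t_{j+1}\) with \(L_{t'_i}=L_{t_i}\). These indices give a second copy~\(L''\) of~\(L'\). On \(L_{t_j}\oplus L''\oplus L'\), an element of~\(\Gamma'\) has images
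  \[
  q_j=\begin{pmatrix}1&0&a\\0&1&0\\0&0&b\end{pmatrix},\qquad
  q_{j+1}=\begin{pmatrix}1&0&0\\0&1&0\\0&0&b\end{pmatrix}.
  \]
  Define a homomorphism \(q'\colon\Gamma'\to\Gamma\) and an element~\(e\) by
  \[
  q'=\begin{pmatrix}1&a&0\\0&b&0\\0&0&1\end{pmatrix},\qquad
  e=\begin{pmatrix}1&0&0\\0&1&p\\0&0&1\end{pmatrix},
  \]
  where \(p\) is diagonal with entries \(p_m\) on~\(W\) and \(1\) on~\(\Z\). By~\eqref{eq:pm}, we have \(e\in\Gamma\), \(ap=a\) and \(pb=bp\). The range of~\(q'\) commutes with those of \(q_j\) and~\(q_{j+1}\), and
  \[
  e^{-1}q'q_{j+1}e=\begin{pmatrix}1&a&ap\\0&b&bp-pb\\0&0&b\end{pmatrix}=q'q_j.
  \]
  Inner automorphisms are trivial on homology. Hence \(q'_*z'+(q_{j+1})_*z'=q'_*z'+(q_j)_*z'\), as needed.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{pro:acyclic}}]
  Split \(\tilde W=\mu\oplus W\) as an Abelian group and identify it with \(L_0\oplus L_{1/3}\). Let \(G\) act on \(\bigoplus L_t\) through~\(\tilde W\), and trivially on the other summands. Conjugation gives an action~\(\theta\) on~\(\Gamma\) that preserves levels, because \(W_{<m}\) and~\(W_{\ge m}\) are submodules and the column~\(0\) of every~\(x\) vanishes. For \(v\in\tilde W\), let \(\epsilon(v)=1+x\), where \(x\) maps the generator of \(L_1=\Z\) to~\(v\) and is zero on the other summands. Then \(\epsilon\colon\tilde W\to\Gamma\) is an equivariant homomorphism that is the identity on~\(\mu\). If the image of~\(v\) lies in~\(W_{\ge m}\), then \(\epsilon(v)\) commutes with all elements of level~\(m\).

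  So each element of~\(\Gamma\) commutes with the ranges of \(\epsilon w_n\) and~\(\epsilon u_n\) for all large~\(n\). Therefore, the automorphisms \(\Ad\epsilon(b_n[g])\circ\theta_g\) and their inverses are eventually constant on each element. Let \(\alpha_g\in\Aut(\Gamma)\) be their limit, and put \(m(g,h)=\epsilon(u[g|h])\). Then \(\alpha_g(\epsilon(v))=\epsilon(gv)\). The equations
  \[
  b_n[g]+g\,b_n[h]-b_n[gh]=u[g|h]-u_n[g|h],\qquad ud=\zeta
  \]
  give
  \begin{gather*}
    \alpha_g\alpha_h=\Ad m(g,h)\circ\alpha_{gh},\\
    \alpha_g(m(h,k))\,m(g,hk)=\zeta(g,h,k)\,m(g,h)\,m(gh,k).
  \end{gather*}

  Any countable subgroup of~\(\Gamma\) lies in another one in which its reduced homology dies. Alternate this step with taking the closure under all \(\alpha_g^{\pm1}\). Starting with \(\epsilon(\tilde W)\), this gives a countable, acyclic, \(\alpha\)-invariant subgroup~\(H^2\). Let \(H^1=(H^2/\mu)\times G\) with the product \((n,g)(n',h)=(n\,\alpha_g(n')\,m(g,h),gh)\). Let it act on~\(H^2\) by \(c_{(n,g)}=\Ad n\circ\alpha_g\). Then \(H^2\to H^1\) is a crossed module with the required properties.
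\end{proof}

\section{Lifting obstructions on UHF algebras}
\label{sec:UHF}

Since \(\T\) and~\(\mu_\fP\) are divisible, \(H^3(G,\mu_\fP)=\Hom(H_3(G),\mu_\fP)\) is a subgroup of \(H^3(G,\T)=\Hom(H_3(G),\T)\).

\begin{theorem}
  \label{the:UHF}
  Let \(G\) be a countable group and \(A\) an infinite-dimensional UHF algebra. Let \(\fP\) be the set of primes~\(p\) with \(A\cong A\otimes\Mat_{p^\infty}\). A class in \(H^3(G,\T)\) is realised on~\(A\) if and only if it belongs to \(H^3(G,\mu_\fP)\).
\end{theorem}

\begin{proof}
  By the determinant argument of~\cite{EGP}, an obstruction on~\(A\) vanishes in the cohomology with coefficients \(\R/\tau(K_0(A))\); see also \cite[Section~2]{Izu}. So its values on~\(H_3(G)\) lie in \(\exp(2\pi\ima\tau(K_0(A)))\). Kernels on~\(A\) pass to all corners of~\(A\), as in the proof of Theorem~\ref{the:pi}. For each prime \(q\notin\fP\), some corner has supernatural number prime to~\(q\). Hence the values lie in~\(\mu_\fP\).

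  For the converse, we may assume \(\fP\neq\emptyset\) and \(A=\Mat_\fP\). Take the crossed module from Proposition~\ref{pro:acyclic}. Let \(N=H^2/\mu\), let \(S\) be its torsion subgroup, and let \(Q=N/S\). Then \(S\) is an Abelian \(\fP\)-group that is normal in~\(H^1\), and \(Q\) is torsion-free and locally nilpotent. As \(Q\) is the quotient of the acyclic group~\(H^2\) by an Abelian \(\fP\)-group, the Hochschild--Serre spectral sequence gives
  \begin{equation}
    \label{eq:Q}
    \tilde H_*(Q,\Z[1/\fP])=0.
  \end{equation}

  Write \(S\) as an increasing union of finite groups. Their regular representations combine to a homomorphism \(\rho\colon S\to U(\Mat_\fP)\). Its restriction to any finite subgroup~\(S'\) is the regular representation in a unital copy of~\(\Mat_{|S'|}\). Let
  \[
  B=\bigotimes_{(H^1/S)\times\N}\Mat_\fP\cong\Mat_\fP.
  \]
  Fix coset representatives for \(H^1/S\). If \(hx=x's\) with representatives \(x,x'\) and \(s\in S\), let \(\sigma_h\) map the factor \((xS,i)\) to the factor \((x'S,i)\) by \(\Ad\rho(s)\). This defines an action~\(\sigma\) of~\(H^1\) on~\(B\). Let \(A'\) be the quotient of \(B\rtimes H^2\) in which each \(z\in\mu\) is identified with the corresponding scalar. It is a twisted crossed product \(B\rtimes N\) with a scalar cocycle. Let \(H^1\) act on~\(A'\) by \(\sigma\) on~\(B\) and by \(c\) on~\(H^2\). With the canonical map \(H^2\to U(A')\), this is an action of the crossed module whose central character is the inclusion of~\(\mu\). It remains to show that \(A'\otimes\Mat_\fP\cong\Mat_\fP\).

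  An element \(h\in H^1\setminus S\) moves all tensor factors. An element \(h\in S\setminus\{1\}\) acts by the same non-trivial automorphism on all the factors \((S,i)\). In both cases, \(\sigma_h\) moves a central sequence by a fixed amount in the trace norm, so it is outer on the tracial von Neumann closure of~\(B\). Hence \(A'\) is simple with a unique trace~\cite{Bed}. It is nuclear because \(N\) is amenable.

  Next we compute the twisted crossed product \(B\rtimes S'\) for a finite subgroup \(S'\subseteq S\). Enumerate the tensor factors of~\(B\). The group~\(S'\) acts on each of them by conjugation with a regular representation. So \(B\rtimes S'\) is the inductive limit of the algebras \(\Mat_\fP^{\otimes n}\otimes C\), where \(C\) is the twisted group algebra of~\(S'\), with generators~\(y_s\). The connecting map is the identity on \(\Mat_\fP^{\otimes n}\) and sends \(y_s\) to \(\lambda_s\otimes y_s\in\Mat_{|S'|}\otimes C\subseteq\Mat_\fP\otimes C\). These elements and the diagonal matrices generate a unital copy of \(\ell^\infty(S')\rtimes S'\cong\Mat_{|S'|}\). So the connecting map factors unitally through \(\Mat_\fP^{\otimes n}\otimes\Mat_{|S'|}\cong\Mat_\fP\). A unital inductive limit of copies of~\(\Mat_\fP\) is isomorphic to~\(\Mat_\fP\). This shows first \(B\rtimes S'\cong\Mat_\fP\) and then \(B\rtimes S\cong\Mat_\fP\).

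  Now \(A'\) is a twisted crossed product of \(B\rtimes S\) by~\(Q\), and after stabilisation it is an ordinary crossed product~\cite{PR}. The group~\(Q\) acts trivially on \(K_*(B\rtimes S)\) because it fixes the class of the unit. It is an increasing union of poly-\(\Z\) groups, so \(A'\) satisfies the UCT. Since \(Q\) is torsion-free and satisfies the Baum--Connes conjecture with coefficients~\cite{HK}, there is Kasparov's spectral sequence~\cite{Kas}
  \[
  H_i(Q,K_j(B\rtimes S))\Rightarrow K_{i+j}(A').
  \]
  By~\eqref{eq:Q}, it is concentrated in the column \(i=0\). So the inclusion \(B\rtimes S\to A'\) is an isomorphism on K-theory.

  Thus \(A'\otimes\Mat_\fP\) is unital, separable, simple, nuclear and UHF-stable, satisfies the UCT, and has a unique trace and \((K_0,[1],K_1)=(\Z[1/\fP],1,0)\). By the classification of such algebras \cite{MS,TWW}, it is isomorphic to~\(\Mat_\fP\).
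\end{proof}

\begin{corollary}
  The conjectures \textup{\ref{I1}--\ref{I3}} hold for all countable groups.
\end{corollary}

\begin{proof}
  A class of order~\(r\) takes values in the \(r\)th roots of unity on~\(H_3(G)\), which gives~\ref{I1}. The class \(\ob_\tau(\kappa)\in H^3(G,\mu_\fP)\) maps to~\(\ob(\kappa)\) under an injective map, which gives~\ref{I2}. Izumi shows in \cite[Section~3.3]{Izu} that \ref{I3} follows from \ref{I2} and the case of~\(\cO_\infty\) by taking tensor products. That case is Theorem~\ref{the:pi}(a).
\end{proof}

\section{Continuous trace algebras and T-duality}
\label{sec:T-duality}

We return to the lifting problem of \cite{CKRW,MP}. Let a Lie group~\(G\) act on a second countable, locally compact Hausdorff space~\(X\), and put \(X_G=(X\times EG)/G\). Cohomology of spaces means \v Cech cohomology.

\begin{theorem}
  \label{the:CT}
  Let \(A\) be a separable continuous trace \(\Cst\)-algebra with spectrum~\(X\). The action of~\(G\) on~\(X\) lifts to a continuous action on \(A\otimes\cO_\infty\otimes\K\) if and only if the Dixmier--Douady class~\(\delta(A)\) lies in the image of \(H^3(X_G,\Z)\to H^3(X,\Z)\).
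\end{theorem}

\begin{proof}
  We may assume that \(A\) is stable, hence locally trivial. If \(\delta(A)\) extends to~\(X_G\), take a stable continuous trace algebra over~\(X_G\) with the extended class. Its pull-back to \(X\times EG\) carries an action of~\(G\). It has the same Dixmier--Douady class as \(C_0(EG,A)\), so the two are isomorphic over \(X\times EG\). The action on \(C_0(EG,A)\) is an action of \(G\ltimes EG\) on~\(A\) that induces the given action on~\(X\). Now apply Theorem~\ref{the:main}.

  Conversely, a lifted action gives a locally trivial bundle over~\(X_G\) with fibre \(\cO_\infty\otimes\K\) that restricts to \(A\otimes\cO_\infty\) over~\(X\). By Theorem~\ref{the:DP}, the infinite loop space \(B{\Aut(\cO_\infty\otimes\K)}\) has \(\pi_1=\Z/2\), \(\pi_2=0\) and \(\pi_3=\Z\). Its first \(k\)-invariant is a stable operation, hence zero or the integral Bockstein of~\(\mathrm{Sq}^2\). Both vanish on classes of degree one. So there is a map to \(K(\Z,3)\) that is an isomorphism on~\(\pi_3\). The map \(K(\Z,3)=B{\Aut(\K)}\to B{\Aut(\cO_\infty\otimes\K)}\) is also an isomorphism on~\(\pi_3\), where it is the unit map \(K_0(\C)\to K_0(\cO_\infty)\). Thus the Dixmier--Douady class extends to a characteristic class for bundles with fibre \(\cO_\infty\otimes\K\). Its value on our bundle over~\(X_G\) restricts to~\(\delta(A)\).
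\end{proof}

For \(G=\R^n\), the condition is empty because \(X_G=X\). In this case, the conclusion also holds for the higher twists of K-theory in~\cite{DP}.

\begin{corollary}
  \label{cor:T-dual}
  Let \(A\) be the section algebra of a locally trivial bundle over~\(X\) with fibre \(\cO_\infty\otimes\K\). Every continuous action of~\(\R^n\) on~\(X\) lifts to a continuous action on~\(A\).
\end{corollary}

\begin{proof}
  The action map and the projection \(\R^n\times X\to X\) are homotopic, so they give isomorphic pull-backs of the bundle. An isomorphism is a continuous map \(\varphi\colon\R^n\to\Aut(A)\) such that \(\varphi(t)\) covers the translation by~\(t\). Then \(\alpha(t,s)=\varphi(t+s)\varphi(s)^{-1}\) is an action of \(\R^n\ltimes E\R^n\), where \(E\R^n=\R^n\). The algebra~\(A\) is stable and \(\cO_\infty\)-stable, since it is isomorphic over~\(X\) to its tensor product with the trivial bundle. Corollary~\ref{cor:principle} applies.
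\end{proof}

Let us sum up what this means for a \(\T^n\)-space with \(H\)-flux. If the flux is non-trivial on an orbit, then \(\R^n\) does not act on the continuous trace algebra~\(A\), and one has to use the crossed module of~\cite{MP} or a non-associative crossed product. The group~\(\R^n\) does act on \(A\otimes\cO_\infty\otimes\K\). This algebra has the same primitive ideal space and K-theory as~\(A\), and it still determines the flux by the proof of Theorem~\ref{the:CT}. Its crossed product by~\(\R^n\) is an associative \(\Cst\)-algebra, to which the Connes--Thom isomorphism and Takai duality apply. It depends on the chosen lift. Theorem~\ref{the:pi}(a) explains why the obstruction disappears: the associator in~\cite{MP} is the exponential of a real cocycle, and the classes of this form are exactly those that \(\cO_\infty\) can carry.

\end{document}
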